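\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Computing Ground States of Spin Chains in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given the Hamiltonian of a gapped chain of $n$ quantum spins, can a classical computer find its ground state in time close to $n$? And if no gap is promised, how long does it take to estimate the ground energy to within $\ve n$? In practice both problems are attacked by sweeping along the chain. The algorithms that come with proofs, however, take polynomial but far from linear time for the first problem, and time $n\cdot 2^{O(1/\ve)}$ for the second.

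We give a deterministic algorithm that makes a single sweep and improves both bounds. For a chain with gap $\Delta$, it finds the ground state to distance $\ve$ in time $n\cdot(n/\ve)^{o(1)}\exp(\tilde O(1/\Delta))$. For an arbitrary chain, it finds the ground energy to within $\ve n$ in time $n\exp(\tilde O(\ve^{-1/2}))$, and we prove that the exponent $1/2$ is optimal under the Exponential Time Hypothesis. The main ingredient is a localization lemma for Gibbs operators.
\end{abstract}

\section{Introduction}
Finding the ground state of a chain of interacting spins is a basic computational task of many-body physics. The standard method is the density matrix renormalization group (DMRG) of White~\cite{Whi92}, which grew out of Wilson's numerical renormalization group~\cite{Wil75}. It moves along the chain and keeps a small subspace of the sites it has passed. For a fixed subspace dimension, a sweep takes linear time. The method works very well, but no theorem guarantees that it keeps the right subspace.

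Theoretical work has asked what can be guaranteed in the worst case. Let $H=\sum_i h_i$ be a chain of $n$ sites of constant dimension, with nearest-neighbor terms $0\preceq h_i\preceq I$. There are two standard problems.

\medskip\noindent\framebox{\begin{minipage}{0.97\linewidth}
\emph{Gapped Ground State:} Given $H$, a number $\Delta>0$ such that $H$ has a unique ground state and spectral gap at least $\Delta$, and $\ve>0$, output a matrix product state (MPS) within distance $\ve$ of the ground state.

\medskip
\emph{Ground Energy Density:} Given $H$ and $\ve>0$, with no promise, output the ground energy of $H$ to within $\ve n$.
\end{minipage}}

\medskip\noindent
Landau, Vazirani and Vidick~\cite{LVV15} solved the first problem in polynomial time for constant $\Delta$. Later algorithms are faster and more general, but to our knowledge none approaches the linear time of a DMRG sweep, even for frustration-free chains. For the second problem, the best general algorithm we know cuts the chain into pieces of length $O(1/\ve)$ and diagonalizes each piece.

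\subsection{Results and Techniques}
One algorithm improves on the state of the art for both problems.

\begin{theorem}[Informal]
For every constant gap, Gapped Ground State can be solved to inverse polynomial accuracy in deterministic time $n^{1+o(1)}$. Ground Energy Density can be solved in deterministic time $n\exp(\tilde O(\ve^{-1/2}))$, and the exponent $1/2$ cannot be lowered unless the Exponential Time Hypothesis (ETH) fails.
\end{theorem}

The formal statements are Theorems~\ref{thm:gapped}, \ref{thm:gapless} and~\ref{thm:lb}. We now describe the ideas behind them.

\paragraph{A Baseline: Charging the Edges.}
The baseline resembles the localization argument with which Daskalakis, Dikkala and Kamath~\cite{DDK18} test Ising models. Let $\rho\propto e^{-wG}$ and $\rho_0\propto e^{-wG_0}$ be Gibbs states whose Hamiltonians differ on $\ell$ edges, so that $G=G_0+g_1+\dots+g_\ell$ with $0\preceq g_j\preceq I$. Their symmetrized KL divergence is
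\begin{equation}\label{eq:skl}
\Tr[(\rho-\rho_0)(\log\rho-\log\rho_0)]=w\sum_{j=1}^{\ell}\Tr[g_j(\rho_0-\rho)]\le w\ell .
\end{equation}
The bound does not involve $G_0$, however large or complicated it is. Moreover, the total is a sum over edges, so an averaging argument reduces a global question to a question about one edge. At zero temperature, (\ref{eq:skl}) says that deleting an edge costs at most one unit of energy (Lemma~\ref{lem:delete}). This already gives the $n\cdot2^{O(1/\ve)}$ baseline.

\paragraph{Localization for Gibbs Operators.}
To go further, we make the same comparison for the operator $e^{-wG}$ itself. We expand it around $e^{-wG_0}$, with the $\ell$ edges forming a window in the chain. The quantity $w\ell$ now bounds the order at which the expansion can be cut off, again whatever $G_0$ is. This order is a sum over edges, so every surviving term uses some edge only $O(w)$ times. Consequently, everything that $e^{-wG}$ does to the left of the window is captured by a small, explicit space of operators (Lemma~\ref{lem:local}).

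Selecting a rarely used edge is an idea of Arad, Kitaev, Landau and Vazirani~\cite{AKLV13}. Their argument first truncates the spectrum outside the window, and the analysis of that truncation uses the locality of the Hamiltonian there. Lemma~\ref{lem:local} assumes no locality outside the window, and its cost depends on the norm only through a double logarithm. This is what allows us to apply it to a Hamiltonian that has already been compressed many times.

\paragraph{Weak Learning and a Single Sweep.}
A sweeping algorithm must decide what to keep before it has read most of its input.
\begin{question}
Is there a small subspace of the sites already passed that is good for every continuation of the chain?
\end{question}
There is, provided we look ahead by one window. In a step that resembles the weak learning of~\cite{DDK18}, we first settle for a short list of candidate vectors, one of which is very slightly correlated with a low-energy state. A polynomial in $e^{-G/\ell}$ amplifies this correlation. We cannot compute the polynomial, since it depends on the whole chain. But we know the space of operators through which it acts, so we apply all of them to all candidates and keep the span (Lemma~\ref{lem:compress}).

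We then \emph{replace} the Hamiltonian by its compression to this span. The sites already passed become one large site, and the algorithm never returns to them. All matrices in the computation therefore stay small, and no trimming of bond dimensions is needed. See Section~\ref{sec:sweep}.

\paragraph{Lower Bounds.}
The lower bound of~\cite{DDK18} hides an interaction graph behind a random perfect matching. Ours also uses a uniformly random matching, here between the variables of a formula and the positions of a chain. The variables diffuse simultaneously, so each one meets its clauses on a time scale $q^2$, where $q$ is the length of the chain. This gives hard instances of size $q\approx\ve^{-1/2}$. See Section~\ref{sec:lb}.

\medskip\noindent
Table~\ref{tab} lists our bounds. We do not show that the dependence on $\Delta$ is optimal, or that the bound for lattices of dimension $D\ge2$ is. Theorem~\ref{thm:gapped} requires a unique ground state.

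\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Problem} & \textbf{Previously} & \textbf{This paper}\\ \hline
Gapped chain, constant $\Delta$, $\ve=1/\poly(n)$ & $n^{O(1)}$ & $n\exp(\tilde O(\log^{2/3}n))$\\ \hline
Gapped and frustration-free, same parameters & $\tilde O(n\,\mathsf{MM}(n))$ & $n\exp(\tilde O(\log^{2/3}n))$\\ \hline
Energy density, chain & $n\exp(O(\ve^{-1}))$ & $n\exp(\tilde O(\ve^{-1/2}))$, ETH-optimal\\ \hline
Energy density, $D$-dimensional lattice & $n\exp(O(\ve^{-D}))$ & $n\exp(\tilde O(\ve^{1/2-D}))$\\ \hline
\end{tabular}
\caption{Running times. $\mathsf{MM}(n)$ is the cost of multiplying $n\times n$ matrices. The notation $\tilde O(x)$ hides powers of $\log x$.}\label{tab}
\end{table}

\subsection{Related Work}
Hastings~\cite{Has07} proved the area law for gapped chains, which implies that their ground states have succinct MPS approximations. The approximate ground space projectors of~\cite{AKLV13} reduced the bond dimension to $\exp(\tilde O(\log^{3/4}n))$. The polynomial-time algorithm of~\cite{LVV15} builds ``viable'' subspaces from left to right. Huang~\cite{Hua14} gave a deterministic algorithm for which the degree of the polynomial does not depend on the gap, and Chubb and Flammia~\cite{CF16} treated degenerate ground spaces.

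The closest work to ours is that of Arad, Landau, Vazirani and Vidick~\cite{ALVV17}. They handle polynomial degeneracy, and they reach time $\tilde O(n\,\mathsf{MM}(n))$ for frustration-free chains with a unique ground state. The step of shrinking a subspace and then repairing it with the left factors of an approximate projector is theirs; see also Abrahamsen~\cite{Abr20}. They shrink at random and build the projector for the original Hamiltonian. We shrink deterministically, using the barycentric spanners of Awerbuch and Kleinberg~\cite{AK04}, and our projector is for the compressed Hamiltonian and appears only in the analysis. Low-rank approximation of thermal and short-time evolution is studied in~\cite{KAA21,Kuw26}.

Without a gap, estimating the ground energy of a chain to inverse polynomial accuracy is QMA-hard~\cite{AGIK09}. Approximation schemes based on deleting edges appear in~\cite{BBT09}. Algorithms that assume a gap or a small bond dimension are given in~\cite{AAI10,SC10,Hua15,DB19}. Our lower bound uses Kitaev's clock construction~\cite{KSV02} and cyclic shifts in the style of Gottesman and Hastings~\cite{GH10}. Anshu et al.~\cite{ABH26} recently constructed chains with entanglement entropy $\Theta(\Delta^{-1/2})$ by a different method, based on quantum expanders.

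\section{Preliminaries}
A \emph{chain} is an operator $H=\sum_{i=1}^{n-1}h_i$ on $(\mathbb C^d)^{\otimes n}$, where $h_i$ acts on sites $i,i+1$ and $0\preceq h_i\preceq I$. We let $\chi$ be such that every $h_i$ is a sum of at most $\chi$ tensor products. One can always take $\chi=d^2$. We write $E(H)$ for the least eigenvalue of $H$. The \emph{gap} is the difference of the two least eigenvalues, counted with multiplicity. The \emph{spread} is the difference of the largest and the least. Norms are operator norms, and $\cL(\cK)$ is the space of operators on $\cK$.

The \emph{compression} $H|_V$ of $H$ to a subspace $V$ is $PHP$ restricted to $V$, where $P$ projects onto $V$. By the min-max principle, compression cannot decrease the $i$th least eigenvalue, for any $i$.

\begin{lemma}\label{lem:delete}
Let $H=H'+\sum_{e\in S}h_e$ with $0\preceq h_e\preceq I$. Then $0\le E(H)-E(H')\le|S|$, and every unit vector $\phi$ satisfies $\langle\phi,H\phi\rangle-E(H)\le\langle\phi,H'\phi\rangle-E(H')+|S|$.
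\end{lemma}
\begin{proof}
Both claims follow from $H'\preceq H\preceq H'+|S|I$.
\end{proof}

Sections~\ref{sec:local} and~\ref{sec:weak} concern the following object. Fix positive integers $k$ and $\ell$, and put $m=k\ell$.

\begin{definition}[Windowed Hamiltonian]
Let $\cC$ and $\mathcal R$ be finite-dimensional spaces, and let $\cK=(\mathbb C^d)^{\otimes\ell}\otimes\mathcal R$. We call $\cC$ the \emph{core} and regard it as site $0$. The next $\ell$ factors are sites $1,\dots,\ell$. A \emph{windowed Hamiltonian} is an operator
\[
G=H_C+g_1+\dots+g_\ell+H_R
\]
on $\cC\otimes\cK$ with the following properties. The Hermitian operator $H_C$ acts on $\cC$, and the Hermitian operator $H_R$ acts on site $\ell$ and $\mathcal R$. Each $g_j=\sum_{u=1}^{\chi}a_{ju}\otimes b_{ju}$ acts on sites $j-1,j$ and satisfies $0\preceq g_j\preceq I$. The spread of $H_C$ is at most $n-\ell$, and the spread of $G$ is at most $n$.
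\end{definition}

Adding multiples of the identity, we always assume that $E(H_C)=E(H_R)=0$. We put $G_0=H_C+H_R$. Then $E(G_0)=0$, and Lemma~\ref{lem:delete} gives $0\le E(G)\le\ell$.

\paragraph{Model of Computation.}
We count arithmetic operations on complex numbers, and we charge $O(N^3)$ for diagonalizing an $N\times N$ Hermitian matrix. Remark~\ref{rem:bits} discusses finite precision.

\section{A Localization Lemma for Gibbs Operators}\label{sec:local}
We first define a space $\cW$ of operators on the core. For $1\le j\le\ell$, let
\[
A_j=H_C+g_1+\dots+g_{j-1}.
\]
This operator acts on sites $0,\dots,j-1$, and its spectrum lies in $[0,n]$. The intervals $I_i=[2^i-1,2^{i+1}-1)$ with $0\le i\le\log_2(n+1)$ cover $[0,n]$. Let $\cF$ be the set of functions $x^p\mathbf 1_{I_i}(x)$ with $0\le p<12m$. It has at most $M=12m\lceil\log_2(2n+2)\rceil$ elements. Consider all products
\begin{equation}\label{eq:word}
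f_0(A_j)\,a_{ju_1}\,f_1(A_j)\cdots a_{ju_r}\,f_r(A_j),\qquad 1\le j\le\ell,\quad 0\le r\le 9k,\quad f_0,\dots,f_r\in\cF .
\end{equation}
Write each product as a block matrix with respect to the standard basis of sites $1,\dots,j-1$. Its blocks are operators on $\cC$, and $\cW$ is the span of all these blocks. Their number, and hence $\dim\cW$, is at most
\begin{equation}\label{eq:K}
K=d^{2\ell}(2\chi M)^{9k+1}.
\end{equation}
Note that $K$ does not depend on $\dim\cC$, and that $\cW$ does not depend on $H_R$.

\begin{lemma}[Localization]\label{lem:local}
For every windowed Hamiltonian $G$ and every $0\le w\le k$, there is $X_w\in\cW\otimes\cL(\cK)$ with $\|e^{-wG}-X_w\|\le2e^{-6m}$.
\end{lemma}

The proof uses the following standard kind of piecewise polynomial approximation.

\begin{lemma}\label{lem:piece}
For each $0\le s\le k$ there is $f_s\in\operatorname{span}\cF$, depending continuously on $s$, such that $|f_s(x)-e^{-sx}|\le e^{-11m}$ for all $x\in[0,n]$.
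\end{lemma}
\begin{proof}
On $I_i$, let $f_s$ be the Taylor polynomial of $e^{-sx}$ of degree $12m-1$ at the midpoint of $I_i$. The disc of radius $3\cdot2^{i-1}$ about the midpoint lies in $\operatorname{Re}x\ge-1$, so $|e^{-sx}|\le e^k$ on it. Points of $I_i$ lie within one third of this radius. By Cauchy's estimates, the error is at most $\frac32e^k3^{-12m}\le e^{-11m}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The Dyson series for $e^{-wG}$ is
\[
\sum_{p\ge0}(-1)^p\sum_{j_1,\dots,j_p}\int_{0\le t_1\le\dots\le t_p\le w}e^{-t_1G_0}g_{j_1}e^{-(t_2-t_1)G_0}\cdots g_{j_p}e^{-(w-t_p)G_0}\,dt .
\]
Every integrand has norm at most $1$. The terms of order $p$ have total measure $(w\ell)^p/p!\le m^p/p!$. Call an edge $j$ \emph{rare} in a term if it appears at most $9k$ times among $j_1,\dots,j_p$.

A term with no rare edge has $p>9m$. All such terms together have norm at most
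\[
\sum_{p>9m}\frac{m^p}{p!}\le e^{-9m}\sum_{p\ge0}\frac{(em)^p}{p!}\le e^{-6m}.
\]
We discard them.

Assign each remaining term to its \emph{last} rare edge $j$. Whether a term is assigned to $j$ depends only on the occurrences of the edges $j,\dots,\ell$. Fix these occurrences and their times, and sum over all occurrences of the edges $1,\dots,j-1$. This sum is unconstrained. In a time interval of length $s$ between two fixed occurrences, it is the Dyson series of $e^{-sA_j}\otimes e^{-sH_R}$. The operators $H_R,g_{j+1},\dots,g_\ell$ act on sites $j,\dots,\ell$ and $\mathcal R$, so they commute with $A_j$. The result is therefore
\begin{equation}\label{eq:term}
\pm(e^{-s_0A_j}\otimes R_0)\,g_j\,(e^{-s_1A_j}\otimes R_1)\cdots g_j\,(e^{-s_rA_j}\otimes R_r),
\end{equation}
where $r\le9k$, $0\le s_i\le k$ and $\|R_i\|\le1$.

Replace each $e^{-s_iA_j}$ in (\ref{eq:term}) by $f_{s_i}(A_j)$. After expanding $g_j$, the new operator is a sum of products (\ref{eq:word}) tensored with operators on the other sites. So it lies in $\cW\otimes\cL(\cK)$. At most $10k$ factors were replaced, so the change has norm at most $(1+e^{-11m})^{10k}-1\le20ke^{-11m}$.

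For each $j$, the data that we fixed have total measure at most $e^m$. Integrating over them and summing over $j$ gives an operator $X_w\in\cW\otimes\cL(\cK)$. The replacements contribute an error of at most $\ell e^m\cdot20ke^{-11m}=20me^{-10m}\le e^{-6m}$.
\end{proof}

\section{Compressing the Core: A Weak Learning Algorithm}\label{sec:weak}
Algorithm~\ref{alg:compress} computes a small subspace of the core. Let $e_1,\dots,e_N$ be the standard basis of $\cC$. The guarantee is as follows.

\begin{lemma}[Compression]\label{lem:compress}
Suppose that $N\le K^3$. Algorithm~\ref{alg:compress} uses $K^{O(1)}$ operations and returns $V\subseteq\cC$ with $\dim V\le K^2$. For every $\mathcal R$ and $H_R$ that make $G$ a windowed Hamiltonian, and for every $0<\gamma\le1$,
\[
E(G|_{V\otimes\cK})\le E(G)+\gamma+\kappa,\qquad\text{where }\ \kappa=256\,nK^8e^{-2k\sqrt{\gamma\ell}}.
\]
If $G$ has no eigenvalue in the open interval $(E(G),E(G)+\gamma)$, the term $\gamma$ can be omitted.
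\end{lemma}

\begin{algorithm}[ht]
\caption{Compress the core of a windowed Hamiltonian}\label{alg:compress}
\begin{algorithmic}[1]
\Function{Compress}{$H_C,g_1,\dots,g_\ell,k$}
\State Compute the products (\ref{eq:word}) and a basis of $\cW$.
\State Compute the set $S$ of candidates given by Lemma~\ref{lem:cand}.
\State Return $V=\operatorname{span}\{We_b: W\in\cW,\ b\in S\}$.
\EndFunction
\end{algorithmic}
\end{algorithm}

We find the candidates in Section~\ref{sec:cand}, construct the amplifying operator in Section~\ref{sec:amp}, and prove Lemma~\ref{lem:compress} in Section~\ref{sec:comb}.

\subsection{Finding Weak Candidates}\label{sec:cand}
We need a few basis vectors on which no operator in $\cW\otimes\cL(\cK)$ can be much smaller than its norm. The construction is that of a barycentric spanner~\cite{AK04}.

\begin{lemma}\label{lem:cand}
With $(KN)^{O(1)}$ operations we can compute a set $S\subseteq\{1,\dots,N\}$ of size at most $K$, depending only on $\cW$, with the following property. For every $X\in\cW\otimes\cL(\cK)$ there are $b\in S$ and a unit vector $\zeta\in\cK$ such that $\|X(e_b\otimes\zeta)\|\ge\|X\|/(2KN)$.
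\end{lemma}
\begin{proof}
Let $W_1,\dots,W_t$ be a basis of $\cW$ that is orthonormal for the Frobenius inner product, where $t\le K$. For each matrix position $(a,b)$, let $x_{ab}\in\mathbb C^t$ list the $(a,b)$ entries of $W_1,\dots,W_t$. Then $\sum_{a,b}x_{ab}x_{ab}^\dagger=I$.

Choose $t$ of these vectors greedily, each time taking one that is farthest from the span of those already chosen. At each step the $N^2$ squared distances sum to at least $1$. So the determinant of the chosen vectors has modulus at least $N^{-t}$.

Now suppose that some $x_{ab}$, expanded in the chosen vectors, has a coefficient of modulus greater than $2$. Exchange it with the corresponding chosen vector. This at least doubles the modulus of the determinant, which can never exceed $1$. After at most $t\log_2N$ exchanges, we reach positions $(a_1,b_1),\dots,(a_t,b_t)$ for which all coefficients have modulus at most $2$. Let $S=\{b_1,\dots,b_t\}$.

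Write $X=\sum_iW_i\otimes R_i$. Its blocks $X_{ab}=\sum_i(x_{ab})_iR_i$ satisfy every linear relation that the vectors $x_{ab}$ satisfy. Hence
\[
\|X\|\le N\max_{a,b}\|X_{ab}\|\le2KN\max_u\|X_{a_ub_u}\|.
\]
Take the maximizing $u$, let $b=b_u$, and let $\zeta$ attain the norm of $X_{a_ub_u}$.
\end{proof}

\subsection{Amplifying a Weak Correlation}\label{sec:amp}
\begin{lemma}\label{lem:filter}
Let $0<\gamma\le1$, and let $Q$ be the spectral projector of $G$ onto $[E(G)+\gamma,\infty)$. There is $X\in\cW\otimes\cL(\cK)$ with $\|X\|\ge\frac12$ and $\|QX\|\le4e^{-k\sqrt{\gamma\ell}}$.
\end{lemma}
\begin{proof}
Let $E=E(G)$, let $T_m$ be the Chebyshev polynomial of degree $m$, and put
\[
F=\frac{T_m\big(e^{-(G-E-\gamma)/\ell}\big)}{T_m(e^{\gamma/\ell})}.
\]
The operator $F$ fixes the ground states of $G$, so $\|F\|\ge1$. On the range of $Q$, the argument of $T_m$ has spectrum in $[0,1]$, where $|T_m|\le1$. Since $\cosh s\le e^{s^2/2}$, we have $T_m(e^{\gamma/\ell})\ge\frac12e^{m\sqrt{2\gamma/\ell}}$. Therefore $\|QF\|\le2e^{-k\sqrt{\gamma\ell}}$.

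The absolute values of the coefficients of $T_m$ sum to at most $(1+\sqrt2)^m$, and $(E+\gamma)/\ell\le2$. Thus
\[
F=\sum_{i=0}^mc_i\,e^{-(i/\ell)G},\qquad\text{with }\ \sum_i|c_i|\le(1+\sqrt2)^me^{2m}\le e^{3m}.
\]
All the times $i/\ell$ are at most $k$. By Lemma~\ref{lem:local}, the operator $X=\sum_ic_iX_{i/\ell}$ satisfies $\|X-F\|\le2e^{-3m}$. This error is at most $\frac12$ and at most $2e^{-k\sqrt{\gamma\ell}}$, which gives both claims.
\end{proof}

\subsection{Combining the Two Steps}\label{sec:comb}
\begin{proof}[Proof of Lemma~\ref{lem:compress}]
The algorithm handles $K^{O(1)}$ matrices of dimension at most $Nd^\ell\le K^4$, and $\dim V\le|S|\dim\cW\le K^2$.

Apply Lemma~\ref{lem:cand} to the operator $X$ of Lemma~\ref{lem:filter}, and let $\xi=X(e_b\otimes\zeta)$. Since $X\in\cW\otimes\cL(\cK)$ and $b\in S$, the vector $\xi$ lies in $V\otimes\cK$. It satisfies $\|\xi\|\ge1/(4K^4)$ and $\|Q\xi\|\le4e^{-k\sqrt{\gamma\ell}}$. Hence $\|Q\xi\|^2\le(\kappa/n)\|\xi\|^2$.

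On the range of $Q$, the operator $G-E(G)$ is at most $n$. On the orthogonal complement it is at most $\gamma$, and it vanishes there if $G$ has no eigenvalue in $(E(G),E(G)+\gamma)$. The Rayleigh quotient of $\xi$ gives both bounds.
\end{proof}

\section{The Sweep}\label{sec:sweep}
We now state the two algorithmic results. Implicit constants may depend on $d$ and $D$.

\begin{theorem}[Gapped Chains]\label{thm:gapped}
Let $H$ be a chain with gap at least $\Delta\in(0,1]$, and let $\ve\in(0,1)$. Put $L=\log\frac{en}{\ve\Delta}$ and $\lambda=2L/\Delta$. A deterministic algorithm outputs a unit MPS within distance $\ve$ of a unit ground state of $H$, in time
\[
n\cdot\exp\Big(O\big(\Delta^{-1}\log^3\lambda+\Delta^{-1/3}L^{2/3}\log\lambda\big)\Big).
\]
This is at most $n\cdot(n/\ve)^{o(1)}\exp(\tilde O(1/\Delta))$, where the $o(1)$ is uniform in $\Delta$.
\end{theorem}

In particular, for $\ve=1/\poly(n)$ the time is $n^{1+o(1)}$ whenever $\Delta\ge(\log n)^{-c}$ for a constant $c<1$.

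\begin{theorem}[No Gap]\label{thm:gapless}
Let $H=\sum_eh_e$ be a nearest-neighbor Hamiltonian on a box of $n$ sites in $\mathbb Z^D$, with $0\preceq h_e\preceq I$, and let $\ve\in(0,\frac12)$. A deterministic algorithm estimates $E(H)$ to within $\ve n$, and outputs a state of energy at most $E(H)+\ve n$, in time
\[
n\cdot\exp\big(O(\ve^{1/2-D}\log^2(1/\ve))\big).
\]
\end{theorem}

Both use Algorithm~\ref{alg:sweep}.

\begin{algorithm}[ht]
\caption{Find a low-energy state of a chain}\label{alg:sweep}
\begin{algorithmic}[1]
\Function{Sweep}{$h_1,\dots,h_{n-1},k,\ell$}
\State Let the core $\cC$ be site $1$, and let $H_C=0$.
\While{at least $\ell$ sites lie outside the core}
\State Let $g_1,\dots,g_\ell$ be the next $\ell$ terms of the chain.
\State $V\gets$ \Call{Compress}{$H_C,g_1,\dots,g_\ell,k$}, and store an orthonormal basis of $V$.
\State $\cC\gets V\otimes(\mathbb C^d)^{\otimes\ell}$ and $H_C\gets(H_C+g_1+\dots+g_\ell)|_{\cC}$.
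\EndWhile
\State Return a ground state of $H_C$ plus the remaining terms, and its energy.
\EndFunction
\end{algorithmic}
\end{algorithm}

At the start of each round, let $G$ be $H_C$ plus all the terms not yet absorbed. By induction, $G$ is the compression of $H$ to the tensor product of the core with the remaining sites. The last absorbed site is a tensor factor of the core, so $g_1$ is an unaltered term of $H$. The operator $H_C$ is a compression of a sum of fewer than $n-\ell$ terms. Thus $G$ is a windowed Hamiltonian. Also $\dim\cC\le K^2d^\ell\le K^3$, so Lemma~\ref{lem:compress} applies. The round replaces $G$ by $G|_{V\otimes\cK}$.

There are at most $n/\ell$ rounds, and the total time is $nK^{O(1)}$. The stored bases and the final vector form an MPS of bond dimension at most $K^3$. Its energy under $H$ is the least eigenvalue of the final $G$.

\begin{proof}[Proof of Theorem~\ref{thm:gapped}]
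Take $\gamma=\Delta/2$ and
\[
k=\ell=\big\lceil C\big(\Delta^{-1}\log^2\lambda+\Delta^{-1/3}L^{2/3}\big)\big\rceil
\]
for a large constant $C$. By (\ref{eq:K}), $\log K=O(\ell(\log\lambda+\log C))$. On the other hand,
\[
k\sqrt{\gamma\ell}\ge\ell\sqrt{C/2}\,\log\lambda\qquad\text{and}\qquad k\sqrt{\gamma\ell}\ge C^{3/2}L/\sqrt2 .
\]
So for large $C$ we have $\kappa\le\ve^2\Delta/(2n)$.

We claim that $E(G)\le E(H)+s\kappa$ after $s$ rounds. If this holds before a round, then $E(G)\le E(H)+\Delta/2$. Since $G$ is a compression of $H$, its second eigenvalue is at least $E(H)+\Delta$. So $G$ has no eigenvalue in $(E(G),E(G)+\gamma)$. By Lemma~\ref{lem:compress}, the round adds at most $\kappa$, which proves the claim.

The output $\psi$ therefore has energy at most $E(H)+\ve^2\Delta/2$. If $\psi_0$ is the ground state, then $1-|\langle\psi,\psi_0\rangle|^2\le\ve^2/2$. Hence $\|\psi-\psi_0\|\le\ve$ for a suitable choice of phase. The time is $n\exp(O(\ell\log\lambda))$, as stated.

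For the last sentence of the theorem, consider two cases. If $\Delta^{-1}\le L/\log^4(2L)$, then $\ell\log\lambda=O(L/\log^{1/3}(2L))=o(\log(n/\ve))$. Otherwise $L=\tilde O(1/\Delta)$, and so $\ell\log\lambda=\tilde O(1/\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gapless}]
We may assume that $\ve$ is below a small constant. Cut the box into sub-boxes of side at most $s=\lceil3D/\ve\rceil$, deleting at most $\ve n/3$ edges. Suppose that in each sub-box we find a state whose energy exceeds the minimum by at most $2\ve/3$ per site. By Lemma~\ref{lem:delete}, the product of these states is the required state, and the sum of their energies is the required estimate.

Let $\ell=\lceil C\ve^{-1/2}\log(1/\ve)\rceil$. Consider a sub-box with $n_0\le s$ slices, each of $\nu\le s^{D-1}$ sites. If $n_0\le\ell$, diagonalize it. Otherwise regard each slice as one site of dimension $d^\nu$. Attach the edges inside each slice to an adjacent bond, and divide the Hamiltonian by $2D\nu$. The result is a chain with $\chi\le\nu d^2+2$.

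Run Algorithm~\ref{alg:sweep} on this chain with $k=\ell\nu$, and take $\gamma=\ve\ell/(6D)\le1$. Then
\[
\log K=O\big(k(\log(1/\ve)+\log C)\big),\qquad k\sqrt{\gamma\ell}\ge kC\log(1/\ve)/\sqrt{6D}.
\]
For large $C$ this gives $\kappa\le\gamma$, so each round adds at most $2\gamma$ to the least eigenvalue. In the original units, the total excess energy is at most
\[
2D\nu\cdot2\gamma\cdot\frac{n_0}{\ell}=\frac23\,\ve\nu n_0 .
\]
Each sub-box takes time $\exp(O(\ell\nu\log(1/\ve)))$, which gives the stated bound.
\end{proof}

\begin{remark}\label{rem:bits}
Exact diagonalization is a convenience. In defining $\cW$, we may replace $A_j$ by a matrix within $e^{-20m}$ of it that has spectrum in $[0,n]$ and a rational spectral decomposition. This less than doubles the error in $f_s(A_j)$, and Lemma~\ref{lem:local} still holds because $40m\le e^{4m}$. Rounding $H_C$ to the same precision after each round moves every eigenvalue by at most $e^{-20m}$, which is negligible in both proofs. Thus numbers of $K^{O(1)}$ bits suffice.
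\end{remark}

\section{Lower Bounds}\label{sec:lb}
ETH implies that 3SAT on formulas with $s$ clauses cannot be decided in time $2^{o(s)}$~\cite{IPZ01}. Under this assumption, Theorem~\ref{thm:gapless} is tight for chains, up to logarithmic factors in the exponent.

\begin{theorem}\label{thm:lb}
There are constants $d$ and $c$ such that, unless ETH fails, no deterministic algorithm estimates $E(H)$ to within $\ve n$, for all chains of local dimension $d$, in time $\poly(n)\exp(\ve^{-1/2}/\log^c(1/\ve))$.
\end{theorem}

We use the quasi-linear PCP theorem~\cite{BS08,Din07}, with the degree reduction of~\cite{PY91}, in the following form. There are constants $\alpha>0$ and $B$, and a polynomial-time map that takes a 3CNF formula with $s$ clauses to a 3CNF formula $\Phi$ with $s\polylog s$ clauses, in which each variable occurs at most $B$ times. If the input is satisfiable, so is $\Phi$. If not, every assignment violates at least an $\alpha$ fraction of the clauses of $\Phi$.

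In Section~\ref{sec:large} we encode $\Phi$ in a chain with large sites. In Section~\ref{sec:small} we reduce the local dimension to a constant. Both steps use an elementary Poincar\'e inequality.

\begin{lemma}\label{lem:path}
Let $\mathsf L$ be the Laplacian of a path on $r$ vertices, so that $\langle f,\mathsf Lf\rangle=\sum_i|f_{i+1}-f_i|^2$. Then $\mathsf L+|v\rangle\langle v|\succeq r^{-2}I$ for every vertex $v$, and the second eigenvalue of $\mathsf L$ is at least $r^{-2}$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, $|f_i|^2\le r(|f_v|^2+\langle f,\mathsf Lf\rangle)$ for each $i$. Summing over $i$ proves the first claim. For the second, take $f$ orthogonal to the constants and apply the first claim to $f-f_v$, whose norm is at least that of $f$.
\end{proof}

\subsection{A Chain with Large Sites}\label{sec:large}
Let $q$ be the least power of two that is at least three times the number of clauses of $\Phi$, and let $b=1+\log_2q$. Add unused variables so that there are exactly $q$ of them. A \emph{token} is a string in $\{0,1\}^b$, read as the name of a variable followed by a value.

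The chain has $q$ positions, and position $i$ holds one token. If there is an $i$th clause, position $i$ also holds a three-state \emph{selector} that picks one of its literals. The token that names the variable of the selected literal, and falsifies that literal, is \emph{forbidden} at $i$. Define
\[
H_\Phi=\sum_{i<q}\tfrac12(I-S_i)+\sum_{i<q}\mathsf{Eq}_i+\sum_i\mathsf{Forb}_i .
\]
Here $S_i$ swaps the tokens at $i$ and $i+1$. The projector $\mathsf{Eq}_i$ tests whether those two tokens name the same variable. The projector $\mathsf{Forb}_i$ tests whether the token at $i$ is forbidden there.

\begin{lemma}\label{lem:large}
If the input formula is satisfiable, then $E(H_\Phi)=0$. Otherwise $E(H_\Phi)\ge\alpha/(24Bq)$.
\end{lemma}
\begin{proof}
Given a satisfying assignment of $\Phi$, select a true literal in each clause. Take the uniform superposition over all matchings of the $q$ variables, with their values, to the $q$ positions. Every term annihilates this state.

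For the second claim, note that $H_\Phi$ preserves the selectors and the multiset of tokens. Fix both. Call a token \emph{bad} if another token names the same variable, or if it is forbidden at some position. The other tokens assign values to distinct variables, and the number of unassigned variables equals the number of bad tokens. A clause is satisfied whenever its selected variable is assigned. Since $\Phi$ has at least $q/6$ clauses, there are at least $\alpha q/(6B)$ bad tokens.

Number the tokens. A state in our sector lifts to a function on the $q!$ orderings, with the same Rayleigh quotient. On such functions $H_\Phi=\frac12\mathsf L+\mathsf D$, where $\mathsf L$ is the Laplacian of the graph of adjacent transpositions and $\mathsf D$ is diagonal. For a token $a$, let $\mathsf L_a$ and $\mathsf D_a$ collect the transpositions and the penalties that involve $a$. Each of these involves at most two tokens, so $\sum_a(\mathsf L_a+\mathsf D_a)\preceq4H_\Phi$.

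The graph of $\mathsf L_a$ is a disjoint union of paths on $q$ vertices, one for each ordering of the other tokens. If $a$ is bad, every such path has a vertex where $\mathsf D_a\ge1$. Lemma~\ref{lem:path} then gives $\mathsf L_a+\mathsf D_a\succeq q^{-2}I$. Summing over the bad tokens proves the claim.
\end{proof}

\subsection{Reduction to Constant Local Dimension}\label{sec:small}
For positive semidefinite $H$ and $H'$, say that $H'$ \emph{simulates} $H$ with loss $\tau\ge1$ if $E(H')\ge\min\{1,E(H)\}/\tau$, and if $E(H)=0$ implies $E(H')=0$. Losses multiply under composition. We will simulate $H_\Phi$ with loss $b^{O(1)}$. Each step uses the following lemma.

\begin{lemma}\label{lem:sim}
Let $H=\sum_eP_e$ and $H'=\sum_iY_i+\sum_eP'_e$, with $P_e\succeq0$ and $0\preceq P'_e\preceq I$. Let $\iota$ be an isometry such that $\iota\iota^\dagger$ is a product of commuting projectors $\Pi_i$. Suppose that, for some $\tau\ge1$:
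\begin{enumerate}
\item $Y_i\Pi_i=0$ and $Y_i\succeq(I-\Pi_i)/\tau$;
\item each $\Pi_i$ commutes with all but at most $\tau$ of the $P'_e$;
\item $\iota^\dagger P'_e\iota=p_eP_e$ with $p_e\ge1/\tau$.
\end{enumerate}
Then $H'$ simulates $H$ with loss $3\tau^3$.
\end{lemma}
\begin{proof}
If $H\psi=0$, then $H'\iota\psi=0$. Now let $\Pi=\iota\iota^\dagger$, and let $\Pi^e$ be the product of those $\Pi_i$ that do not commute with $P'_e$. For every $\phi$,
\[
\|(P'_e)^{1/2}\Pi\phi\|\le\|(P'_e)^{1/2}\Pi^e\phi\|\le\|(P'_e)^{1/2}\phi\|+\|(I-\Pi^e)\phi\|.
\]
Thus $\Pi P'_e\Pi\preceq2P'_e+2(I-\Pi^e)$. For commuting projectors, the complement of the product is at most the sum of the complements. Hence
\[
\tau^{-1}\iota H\iota^\dagger+(I-\Pi)\preceq2\sum_eP'_e+(2\tau+1)\sum_i(I-\Pi_i)\preceq3\tau^2H'.
\]
The least eigenvalue of the left side is at least $\min\{1,E(H)\}/\tau$.
\end{proof}

As an intermediate model, we allow terms that can be measured in one pass over an interval.

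\begin{definition}[Scan]
Give each site of an interval $\{1,\dots,r\}$ an ancilla of constant dimension. Let $U=U_r\cdots U_1$, where the unitary $U_t$ acts on sites $t-1,t$ and their ancillas, and $U_1$ acts only on site $1$ and its ancilla. Let $\Theta$ be a projector on the last ancilla. The operator $\langle0|U^\dagger\Theta U|0\rangle$, where $|0\rangle$ is the initial state of all the ancillas, is a \emph{scan}.
\end{definition}

We need two examples. First, let a finite automaton with position-dependent transitions read the outcomes of a projective measurement at each site. The projector onto acceptance is a scan, in which $U_t$ writes the $t$th state of the automaton into ancilla $t$.

Second, let $Z$ be the cyclic shift of an interval, which is a product of consecutive adjacent swaps. Then $\frac14(I-Z)^\dagger(I-Z)$ is a scan. We prepare a control qubit in $|+\rangle$, carry it along the ancillas while it controls the swaps, and project it onto $|-\rangle$ at the end.

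\paragraph{From Tokens to Scans.}
Take $q+1$ consecutive \emph{stations} of $b$ sites each. A site has two \emph{lanes}, each with alphabet $\{0,1,\circ\}$, where $\circ$ is a blank. \emph{Track} $i$ consists of lane $i\bmod2$ in stations $i$ and $i+1$. The $q$ tracks are disjoint, and we delete the lanes that belong to no track. Selector $i$ is attached to the first site of station $i$.

Let $Z_i$ be the cyclic shift of track $i$. Encode the token $y$ at position $i$ as
\[
\iota_i|y\rangle=(2b)^{-1/2}\sum_{t=0}^{2b-1}Z_i^t\,|y\circ^b\rangle,
\]
and let $\Pi_i=\iota_i\iota_i^\dagger$. Call a word on a track \emph{defective} if it has no blank, or has only blanks, or begins with a bit and ends with a blank without being of the form $y\circ^b$. The cyclic orbits that contain no defective word are exactly the orbits of the words $y\circ^b$.

Let $Y_i$ be the sum of two scans: $\frac14(I-Z_i)^\dagger(I-Z_i)$ and the projector onto defective words. Then $Y_i\Pi_i=0$. On each orbit, $(I-Z_i)^\dagger(I-Z_i)$ is the Laplacian of a cycle of length at most $2b$, and it dominates the Laplacian of a path. Lemma~\ref{lem:path} gives $Y_i\succeq(I-\Pi_i)/(16b^2)$.

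We replace the terms of $H_\Phi$ as follows.
\begin{itemize}
\item Replace $\frac12(I-S_i)$ by the projector that tests that station $i+1$ has no blank and is odd under exchanging its two lanes. An automaton decides this by multiplying the eigenvalues of the lane exchanges at the individual sites.
\item Replace $\mathsf{Eq}_i$ by the test that station $i+1$ has no blank and that its two lanes name the same variable.
\item Replace $\mathsf{Forb}_i$ by the test that the part of track $i$ in station $i$ spells the forbidden token.
\end{itemize}
All of these are scans. Exactly one shift of an encoded token fills a given station. So condition 3 of Lemma~\ref{lem:sim} holds with $p_e=(2b)^{-2}$ in the first two cases and $p_e=(2b)^{-1}$ in the third. Each $\Pi_i$ meets at most five of these terms. We have thus simulated $H_\Phi$ by a sum of scans, with loss $b^{O(1)}$.

These scans fall into seven families, each on disjoint intervals. There are two families for the even tracks, two for the odd tracks, and three for the stations.

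\paragraph{From Scans to Local Terms.}
Call an operator $P$ \emph{short} if it acts on at most three consecutive sites and $0\preceq P\preceq I$. We may assume that $b\ge3$.

\begin{lemma}\label{lem:unroll}
Let $H$ act on a line of sites of dimension $O(1)$. Suppose that it is a sum of short terms and of scans on one or two consecutive stations, and that each site meets $O(1)$ terms. Fix a family of its scans on disjoint intervals. Then $H$ is simulated with loss $b^{O(1)}$ by a Hamiltonian of the same kind on the same line, whose scans correspond to the remaining scans of $H$ and have the same intervals.
\end{lemma}
\begin{proof}
Let $J=\{1,\dots,r\}$ be the interval of a scan in the family, with gates $U_1,\dots,U_r$. Enlarge each site of $J$ by its ancilla and by one \emph{flag} bit. Write $|t\rangle$ for the flag string $1^t0^{r-t}$, and call these strings legal. Define
\[
\iota_J\psi=(r+1)^{-1/2}\sum_{t=0}^{r}|t\rangle\otimes U_t\cdots U_1(\psi\otimes|0\rangle),\qquad\Pi_J=\iota_J\iota_J^\dagger .
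\]
Let $Y_J$ be the sum of the following short terms:
\begin{enumerate}
\item[(a)] for each pair of adjacent flags, the projector onto the pattern $01$;
\item[(b)] for each $1\le t\le r$, the operator
\[
\tfrac12\big(|t-1\rangle\langle t-1|+|t\rangle\langle t|-|t\rangle\langle t-1|\otimes U_t-|t-1\rangle\langle t|\otimes U_t^\dagger\big),
\]
where the clock states are read from flags $t-1,t,t+1$ only;
\item[(c)] for each $t$, the projector onto flag $t$ being $0$ while ancilla $t$ is orthogonal to $|0\rangle$.
\end{enumerate}
These terms preserve the span of the legal strings. On its orthogonal complement, $Y_J\succeq I$ by (a). On the legal span, conjugate by $\sum_t|t\rangle\langle t|\otimes U_t\cdots U_1$. The terms (b) become half the Laplacian of the path $0,\dots,r$. The terms (c) are unchanged. They vanish when all ancillas are in state $|0\rangle$, and otherwise they penalize the vertex $t=0$. So $Y_J\Pi_J=0$, and Lemma~\ref{lem:path} gives $Y_J\succeq(I-\Pi_J)/(2(r+1)^2)$.

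Replace the scan on $J$ by the short term that projects flag $r$ onto $1$ and applies $\Theta$ to the last ancilla. For this term, $p_e=1/(r+1)$.

Multiply every other term $P$ of $H$ by the projector onto all the new flags in its interval being $0$. A short term stays short. A scan stays a scan, since one more ancilla bit per site can record whether all flags so far were $0$. When these flags are $0$, the gates applied so far act outside the interval of $P$, so they commute with $P$. The interval of $P$ meets at most two intervals of the family. Hence condition 3 of Lemma~\ref{lem:sim} holds with $p_e\ge(2b+1)^{-2}$.

Each $\Pi_J$ meets $O(b)$ terms. Lemma~\ref{lem:sim} therefore applies with $\tau=O(b^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Apply Lemma~\ref{lem:unroll} seven times, so that only short terms remain. Group the sites in pairs, add idle tensor factors to make their dimensions equal, and divide by a constant. In polynomial time we obtain a chain $H$ of constant local dimension on $n=O(q\log q)$ sites. Its matrix entries come from a fixed finite set.

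By Lemma~\ref{lem:large}, $E(H)=0$ if the input formula is satisfiable, and otherwise $E(H)\ge1/(q\polylog q)$. An estimate to within $\ve n$, for a suitable $\ve=1/(q^2\polylog q)$, distinguishes the two cases. Since $q=s\polylog s$, we have $\ve^{-1/2}=s\polylog s$. For large enough $c$, the assumed algorithm would decide 3SAT in time $2^{o(s)}$.
\end{proof}

\end{document}
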